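\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\st}{\mathsf{start}}
\newcommand{\gl}{\mathsf{goal}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title{Probabilistically Checkable Reconfiguration Proofs\\ without the PCP Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The PCRP theorem, due to Hirahara and Ohsaka and to Karthik C.~S. and Manurangsi,
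characterizes $\PSPACE$ by proofs that change one bit at a time and are spot-checked
with a constant number of queries. Its known proofs call a PCP of proximity,
and so rest on the whole PCP theorem.

We give a short proof that uses no PCP and no locally testable code.
The tape of a Turing machine is kept as two stacks in an expander code on which pushing a symbol
is a local operation. Local testability is unnecessary, because a word that changes one bit
at a time cannot drift away from a codeword unnoticed.
Apart from Savitch's theorem, which gives the easy direction,
the only result we import is the existence of explicit expander graphs.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{reconfiguration sequence} is a finite sequence of binary strings of equal length
in which neighbors differ in at most one bit.
The basic question of approximate reconfiguration is how many constraints
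such a sequence has to violate on its way from one solution to another.

\begin{definition}[\textsc{Maxmin $q$-CSP Reconfiguration}, Boolean case \cite{IDH11,Ohs23}]
An instance is a list of constraints, each on $q$ Boolean variables, with two satisfying assignments.
Its \emph{value} is the largest $s$ such that some reconfiguration sequence joins the two assignments
and each of its members satisfies at least an $s$-fraction of the constraints.
\end{definition}

\begin{example}\label{ex:barrier}
Impose $z_i=z_j$ for all pairs among an even number $N$ of variables.
Every reconfiguration sequence from $0^N$ to $1^N$ meets a string with $N/2$ ones,
which violates more than half of the constraints.
We know this after examining the strings at just one distance from $0^N$.
\end{example}

This paper shows that barriers of this kind, supplied by an expander code,
suffice to make the value $\PSPACE$-hard to approximate.

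\subsection{Background}

Ito et al.~\cite{IDH11} asked whether reconfiguration problems are $\PSPACE$-hard to approximate.
Ohsaka~\cite{Ohs23} showed that many of them are if the problem above is,
an assumption he named the Reconfiguration Inapproximability Hypothesis.
Hirahara and Ohsaka~\cite{HO24} and, independently, Karthik C.~S. and Manurangsi~\cite{KM23,GKMRW25}
proved the hypothesis. Their result is now called the
\emph{probabilistically checkable reconfiguration proof} (PCRP) theorem.
Ohsaka~\cite{Ohs25} later gave a simpler, modular proof.

All three proofs create the gap with a \emph{PCP of proximity} (PCPP) \cite{BGHSV06,DR06}
of constant query complexity and polynomial length.
The existence of such PCPPs is a strengthening of the PCP theorem \cite{AS98,ALMSS98,Din07},
and it accounts for most of the difficulty of these proofs.

\subsection{Our Results}

We prove the PCRP theorem directly, in the form stated in \cite{HO24}.

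\begin{theorem}[PCRP theorem]\label{thm:main}
A language $L$ belongs to $\PSPACE$ if and only if there are a verifier $V$,
using $O(\log|x|)$ random bits and $O(1)$ queries on input $x$,
and polynomial-time computable binary proofs $\pi^\st(x)$ and $\pi^\gl(x)$,
such that for every $x$:
\begin{itemize}
\item \textup{(Completeness)} If $x\in L$, some reconfiguration sequence from $\pi^\st(x)$ to $\pi^\gl(x)$
consists of proofs that $V(x)$ accepts with probability $1$.
\item \textup{(Soundness)} If $x\notin L$, every reconfiguration sequence from $\pi^\st(x)$ to $\pi^\gl(x)$
contains a proof that $V(x)$ accepts with probability less than $\frac12$.
\end{itemize}
\end{theorem}

The statement is not new; the contribution is its proof, which is all in Section~\ref{sec:PCRP}.
To our knowledge it is the first that avoids the PCP theorem.
It has no proof composition, low-degree test, or alphabet reduction,
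and it starts from a Turing machine rather than from a complete problem.
A machine that uses $n$ tape cells gets proofs of $O(n^2)$ bits.
The constants are large, and we do not try to optimize them.

\section{Proof Overview}

\paragraph{A barrier replaces local testing.}
A PCP verifier must cope with an arbitrary string.
A PCRP verifier need only cope with strings that can be reached from $\pi^\st$ without being caught.
Suppose a word is close to a codeword and one of its symbols changes. It is still fairly close.
In an expander code, a word that is fairly close to a codeword fails a fraction of the checks
proportional to its distance. So if the word passes most checks, it is as close as before.
As in Example~\ref{ex:barrier}, words far from the code never enter the argument.

\paragraph{A cyclic symmetry turns the code into a stack.}
We use a code of characteristic $2$ that is invariant under a permutation $S$ of the positions
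whose order is a power of two. Then $P=I+S$ is nilpotent.
For a suitable codeword $v$, we encode the string $a_0\cdots a_{n-1}$ as $\sum_i a_iP^iv$.
Pushing a symbol $a$ onto the front of the string is the map $w\mapsto Pw+av$,
and each entry of the result depends on two entries of $w$.
A step of a Turing machine pops one half of the tape and pushes onto the other,
so it can be checked at one random position,
\emph{provided} that both configurations are known to be nearly encoded correctly.

\paragraph{The next configuration is built in a scratch register.}
To secure this proviso, the prover may alter a scratch register only by applying $S$
and adding multiples of $v$.
These operations are local and invertible, and they generate exactly the valid encodings.
When the scratch register holds a neighbor of the current configuration, the two may be swapped.

\paragraph{Two banks give perfect completeness.}
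The proof has two banks of registers and a flag for each that says whether it is live.
A bank that is not live is ignored, so it can be rewritten bit by bit.
To become live, it must be related to the other bank by one of the operations above.

\section{Related Work}

Hirahara and Ohsaka~\cite{HO24} combine a locally testable code, a smooth PCPP,
an erasure symbol, and an alphabet reduction.
Karthik C.~S. and Manurangsi~\cite{KM23} use four encoded assignments, four PCPPs, and majority decoding.
Ohsaka~\cite{Ohs25} performs a robustization step and then composes with a PCPP.
Our two banks follow \cite{HO24}, where one encoded vertex is held while the other is rewritten.
Our flags follow the variable of \cite{KM23} that selects the active test.
An attempt to imitate Dinur's proof, and the obstacles it meets, is discussed in \cite{Ohs24}.
Sharp inapproximability factors are derived from the PCRP theorem in \cite{HO26}.

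The coding ingredients are known.
Our code is a Tanner code \cite{Tan81}, analyzed in the manner of Sipser and Spielman~\cite{SS96}.
Tanner codes with a long cyclic symmetry and expanding parity checks were constructed by
Panteleev and Kalachev~\cite{PK22}, and explicitly by Jeronimo et al.~\cite{JMOPT22}.
We can afford much weaker parameters, so we obtain the symmetry from one zig-zag step \cite{RVW02}
and include the proof.
Protecting a memory by a low-density code goes back to Taylor~\cite{Tay68},
and the energy barriers of such codes are familiar in statistical physics \cite{MS06}.
Anshu et al.~\cite{ABGNV26} use fault tolerance against adversarial errors
to build PCPs with polylogarithmically many queries.
Finally, we use the classical fact that letting a deterministic computation
also run backwards does not change its outcome \cite{LP82}.

\section{Preliminaries}

\subsection{Notations}

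For words $w,w'$ indexed by the same positions, $\Delta(w,w')$ is the fraction of positions where they differ.
For tuples of words, $\Delta$ is the maximum of the distances between corresponding components.
Two objects are \emph{$\delta$-close} if their distance is at most $\delta$.
A \emph{verifier} is a randomized polynomial-time algorithm that reads its input $x$,
queries bits of a proof nonadaptively, and accepts or rejects.

\subsection{Expander Graphs}

\begin{theorem}[Explicit expanders \cite{GG81}; see {\cite[Section~8]{HLW06}}]\label{thm:expander}
There is a power of two $d\ge 32$ with the following property.
For every power of four $\ell$, one can construct in time polynomial in $\ell$
a $d$-regular undirected multigraph on $\ell$ vertices whose normalized adjacency matrix
has operator norm at most $\lambda=\frac1{32}$ on the vectors with sum zero.
\end{theorem}

For instance, the $8$-regular Margulis--Gabber--Galil graph on $\Z_{\sqrt\ell}\times\Z_{\sqrt\ell}$
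has norm at most $5\sqrt2/8$ on these vectors, and its $32$nd power will do.

\subsection{Turing Machines}\label{sec:TM}

Let $L\in\PSPACE$. Fix a deterministic one-tape machine for $L$, with states $Q$ and tape alphabet $\Gamma$,
that moves its head at every step and on input $x$ stays within $n$ cells,
where $n$ is a fixed polynomial in $|x|$.
A \emph{configuration} is a triple $(h,l,r)$.
Here $h\in Q\times\Gamma$ is the state together with the scanned symbol,
and $l,r\in\Gamma^*$ are the tape contents to the left and right of the head, both read outward,
with $|l|+|r|=n-1$.
Let $K^\st$ be the initial configuration on $x$.
As usual, the machine erases its tape and returns to the first cell before accepting.
Thus there is a configuration $K^\gl$, depending only on $n$ and without a successor,
such that $x\in L$ if and only if $K^\st$ leads to $K^\gl$.

Two configurations are \emph{consecutive} if one is the successor of the other.
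There is a finite set of \emph{rules} $(h,a,h',c)$, with $a,c\in\Gamma$ and independent of $x$,
such that the consecutive pairs are exactly the pairs of configurations
\begin{equation}\label{eq:rule}
\bigl\{(h,\,al,\,r),\ (h',\,l,\,cr)\bigr\}\qquad\text{with $(h,a,h',c)$ a rule.}
\end{equation}
Indeed, suppose that in state $q$, scanning $s$, the machine writes $s'$ and enters state $q'$.
For every $g\in\Gamma$, include the rule $((q,s),g,(q',g),s')$ if it moves left,
and the rule $((q',g),s',(q,s),g)$ if it moves right.

\section{Probabilistically Checkable Reconfiguration Proofs}\label{sec:PCRP}

We construct the code, express the computation as a reachability problem on codewords,
and then give the verifier.

\subsection{An Expander Code That Stores a Stack}

Let $D=d^2$, and fix a finite field $\F$ of characteristic $2$ with $|\F|\ge D$.

\begin{lemma}\label{lem:code}
Given $n$, one can construct in time polynomial in $n$:
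a set $J$ of $N=O(n^2)$ positions, where $N\ge2^{10}$ is a power of two;
a permutation $\sigma$ of $J$; a word $v\in\F^J$;
and for each $j\in J$ a \emph{check}, which is a homogeneous linear system in at most $2D$ entries of a word.
Let $C\subseteq\F^J$ be the space of words passing all checks, let $(Sw)_j=w_{\sigma(j)}$,
and let $P=I+S$. Then:
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} $SC=C$.
\item\label{C2} If $c\in C$ and $\Delta(w,c)=\gamma\le\frac1{64}$,
then $w$ fails at least a $\frac\gamma2$-fraction of the checks.
In particular, two codewords that are $\frac1{64}$-close are equal.
\item\label{C3} $v\in C$, $P^{n-1}v\ne0$, and $P^nv=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be the least power of four with $\ell\ge2n$,
and identify the vertices of the graph of Theorem~\ref{thm:expander} with $\Z_\ell$.
Build a bipartite multigraph whose two sides are copies of $\Z_\ell\times\Z_\ell$.
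For each two-step walk $\omega=(a,u,b)$ in the expander, counted with multiplicity, and each $z\in\Z_\ell$,
it has an edge $(\omega,z)$ from $(a,z)$ on the left to $(b,z+u)$ on the right.
Let $J$ be the set of edges, and put $\sigma(\omega,z)=(\omega,z+1)$.
Every vertex has degree $D$, and $N=\ell^2D$.

Fix an order on the walks, and use it to order the edges at each vertex.
Fix distinct $\alpha_1,\dots,\alpha_D\in\F$.
A word \emph{satisfies} a vertex if its entries $w_1,\dots,w_D$ on the edges at that vertex obey
$\sum_k\alpha_k^iw_k=0$ for $0\le i<D/4$.
Since Vandermonde matrices are invertible, a nonzero solution has more than $D/4$ nonzero entries.
Check $j$ requires both endpoints of the edge $j$ to be satisfied.

\emph{Proof of \ref{C1}.}
On either side, $\sigma$ carries the ordered list of edges at $(a,z)$ to the ordered list at $(a,z+1)$.

\emph{Proof of \ref{C2}.}
Let $A$ and $B$ be sets of left and right vertices, each of density at most $\theta$.
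We first bound the fraction of edges between them.
Let $\varphi(u,z)$ be the probability that $(a,z)\in A$ for a random neighbor $a$ of $u$ in the expander,
and let $\bar\varphi(z)=\E_u\varphi(u,z)$. Define $\psi$ and $\bar\psi$ in the same way from $B$.
In the $L^2$ norm of the uniform distribution, all four functions have norm at most $\sqrt\theta$.
Theorem~\ref{thm:expander}, applied for each $z$, shows that $\varphi-\bar\varphi$ and $\psi-\bar\psi$
have norm at most $\lambda\sqrt\theta$.
For uniform $u$ and $z$, both $(u,z+u)$ and $(z,z+u)$ are uniform pairs.
Replacing $\varphi$ by $\bar\varphi$ and then $\psi$ by $\bar\psi$, with Cauchy--Schwarz each time,
we find that the fraction of edges between $A$ and $B$ is
\begin{equation}\label{eq:mixing}
\E\bigl[\varphi(u,z)\,\psi(u,z+u)\bigr]
\le\E\bigl[\bar\varphi(z)\,\bar\psi(z+u)\bigr]+2\lambda\theta
\le\theta^2+2\lambda\theta .
\end{equation}
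Now call an edge \emph{wrong} if $w$ and $c$ differ on it,
and call a vertex \emph{heavy} if it meets more than $D/4$ wrong edges.
The heavy vertices have density at most $4\gamma$ on each side.
By \eqref{eq:mixing}, the fraction of edges with two heavy endpoints is at most
$16\gamma^2+\gamma/4\le\gamma/2$.
So at least $\gamma N/2$ edges are wrong and have an endpoint that is not heavy.
At such an endpoint $w-c$ has between $1$ and $D/4$ nonzero entries, so $w$ does not satisfy it.

\emph{Proof of \ref{C3}.}
Each of the $2\ell^2$ vertices imposes $D/4$ equations, so $\dim C\ge N/2$.
The kernel of $P$ consists of the words that are constant on the orbits of $\sigma$, and has dimension $N/\ell$.
Hence $\dim\ker P^{n-1}\le(n-1)N/\ell<N/2$,
and Gaussian elimination finds $v_0\in C$ with $P^{n-1}v_0\ne0$.
As $\ell$ is a power of two and the characteristic is $2$, we have $P^\ell=I+S^\ell=0$.
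Take $v=P^kv_0$ for the largest $k$ with $P^{n-1+k}v_0\ne0$. It lies in $C$ by \ref{C1}.
\end{proof}

Define $\Enc\colon\F^n\to C$ by $\Enc(a_0\cdots a_{n-1})=\sum_ia_iP^iv$, and let $\cE$ be its image.
This linear map is injective: if $a_i$ is the first nonzero symbol,
then $P^{n-1-i}$ sends the sum to $a_iP^{n-1}v\ne0$.
Since $P^nv=0$, we have the \emph{push identity}
\begin{equation}\label{eq:push}
P\,\Enc(a_0\cdots a_{n-1})+av=\Enc(a\,a_0\cdots a_{n-2}).
\end{equation}
Moreover, $\cE$ is the set of all $g(S)v$ with $g$ a polynomial, because $P$ and $S$ differ by $I$.
In particular, $S\cE=\cE$.

\subsection{Computation as Reachability on Codewords}

Take the machine and the number $n$ of Section~\ref{sec:TM}.
Choose $\F$ large enough to regard $\Gamma$ as a subset of $\F\setminus\{0\}$
and $Q\times\Gamma$ as a subset of $\F$. This choice does not depend on $x$.
A triple $X\in\cE^3$ \emph{represents} the configuration $(h,l,r)$ if
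$X_1=hv$, the string encoded by $X_2$ begins with $l0$, and the string encoded by $X_3$ begins with $r0$.
As $0\notin\Gamma$, a triple represents at most one configuration.
The standard representative of $K=(h,l,r)$ is
$\langle K\rangle=\bigl(hv,\Enc(l0\cdots0),\Enc(r0\cdots0)\bigr)$.

A \emph{bank} is a pair $(X,Y)$ of triples of words in $\F^J$; the triple $Y$ is the scratch register.
We use the following constant number of \emph{moves}. Each move $\mu$ has a map $f_\mu$ on banks.
\begin{itemize}
\item An \emph{edit} is given by $e\in\{0,1\}$ and $a_1,a_2,a_3\in\F$.
Its map keeps $X$ and replaces each $Y_k$ by $S^eY_k+a_kv$. It is allowed at every bank.
One of the edits is the identity.
\item A \emph{swap} is given by a rule $(h,a,h',c)$. Its map is $(X,Y)\mapsto(Y,X)$.
It is allowed at the banks that satisfy its \emph{guard}
\begin{equation}\label{eq:guard}
X_1=hv,\qquad Y_1=h'v,\qquad X_2=PY_2+av,\qquad Y_3=PX_3+cv .
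\end{equation}
\end{itemize}
Every $f_\mu$ is a bijection that preserves $\Delta$ and maps $\cE^6$ onto itself.
Let $\cR$ be the undirected graph on $\cE^6$ that joins $U$ to $f_\mu(U)$ whenever $\mu$ is allowed at $U$.
Put $U^\st=(\langle K^\st\rangle,0)$ and $U^\gl=(\langle K^\gl\rangle,0)$.

\begin{lemma}\label{lem:reach}
$x\in L$ if and only if $U^\st$ and $U^\gl$ are connected in $\cR$.
\end{lemma}

\begin{proof}
By Horner's rule, edits connect $(X,0)$ to $(X,Y)$ for all $X,Y\in\cE^3$.
If $K$ and $K'$ are consecutive, then by \eqref{eq:rule} and \eqref{eq:push}
a swap joins $(\langle K\rangle,\langle K'\rangle)$ and $(\langle K'\rangle,\langle K\rangle)$.
Hence $(\langle K\rangle,0)$ is connected to $(\langle K'\rangle,0)$. This proves the ``only if'' direction.

For the converse, let $X,Y\in\cE^3$ satisfy \eqref{eq:guard}, and suppose that $X$ represents a configuration.
By \eqref{eq:push} and $a\ne0$, this configuration has the form $(h,al,r)$,
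and the string encoded by $Y_2$ begins with $l0$.
Then $|r|\le n-2$, so \eqref{eq:push} also shows that the string encoded by $Y_3$ begins with $cr0$.
Thus $Y$ represents $(h',l,cr)$, which is consecutive to $(h,al,r)$.
Symmetrically, with the second and third words exchanged,
if $Y$ represents a configuration then $X$ represents a consecutive one.

The machine is deterministic and $K^\gl$ has no successor,
so of two consecutive configurations either both or neither lead to $K^\gl$.
Since edits keep $X$, the property ``$X$ represents a configuration that leads to $K^\gl$''
is therefore the same for all vertices $(X,Y)$ in a component of $\cR$.
It holds at $U^\gl$. If it holds at $U^\st$, then $x\in L$.
\end{proof}

\subsection{The PCRP System}

\subsubsection{Verifier Description}

A proof is a tuple $(b_0,b_1,\mu,W_0,W_1)$ of two bits, the name of a move, and two banks.
Bank $W_i$ is \emph{live} if $b_i=1$.
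Field elements are written with $\log_2|\F|$ bits, and unused names denote the identity edit,
so every binary string of the right length is a proof.

\begin{framed}
\noindent\textbf{Verifier $V_0(x)$.}
Construct the code of Lemma~\ref{lem:code}, read $b_0,b_1,\mu$, and pick $j\in J$ uniformly.
Accept if all three tests pass.
\begin{enumerate}
\item At least one bank is live.
\item All six words of each live bank pass check $j$.
\item If both banks are live, then $W_1$ and $f_\mu(W_0)$ agree at position $j$ in all six words.
If in addition $\mu$ is a swap, then $W_0$ satisfies the equations \eqref{eq:guard} at position $j$.
\end{enumerate}
\end{framed}

The verifier runs in polynomial time and uses $\log_2N=O(\log|x|)$ random bits.
It needs only $b_0,b_1,\mu$ and the entries of the twelve words at $j$, at $\sigma(j)$,
and at the positions of check $j$. These are $O(1)$ bits, whose locations depend only on $x$ and $j$.
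With $\mathrm{id}$ the identity edit, set
\[
\pi^\st(x)=(1,0,\mathrm{id},U^\st,0),\qquad \pi^\gl(x)=(1,0,\mathrm{id},U^\gl,0).
\]
Both are computable in polynomial time and are accepted with probability $1$.

\subsubsection{Completeness and Soundness}

\begin{lemma}\label{lem:complete}
If $x\in L$, then some reconfiguration sequence from $\pi^\st(x)$ to $\pi^\gl(x)$
consists of proofs that $V_0(x)$ always accepts.
\end{lemma}

\begin{proof}
For a vertex $U$ of $\cR$ and $i\in\{0,1\}$,
let $[i,U]$ be the set of proofs with $b_i=1$, $b_{1-i}=0$, and $W_i=U$.
This set is a subcube, so it is connected under bit flips, and its members are always accepted.
If $\mu$ is allowed at $U$, then the proof $(1,1,\mu,U,f_\mu(U))$ is always accepted,
and it is one flip away from both $[0,U]$ and $[1,f_\mu(U)]$.
In particular, the identity edit links $[0,U]$ to $[1,U]$.
So $[0,U]$ is linked to $[0,U']$ whenever $U$ and $U'$ are adjacent in $\cR$.
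Now apply Lemma~\ref{lem:reach}.
\end{proof}

\begin{lemma}\label{lem:sound}
Let $\eps=2^{-10}$. If $x\notin L$, then every reconfiguration sequence from $\pi^\st(x)$ to $\pi^\gl(x)$
contains a proof that $V_0(x)$ rejects with probability more than $\eps$.
\end{lemma}

The theorem follows from these two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $L\in\PSPACE$, let $V$ run $V_0$ independently $2^{10}$ times on the same proof
and accept if every run accepts.
Completeness is Lemma~\ref{lem:complete}.
Soundness follows from Lemma~\ref{lem:sound}, since $(1-\eps)^{1/\eps}<\frac12$.

Conversely, suppose that $L$ has such a verifier.
Then $x\in L$ if and only if $\pi^\gl(x)$ can be reached from $\pi^\st(x)$ through proofs that are always accepted.
A nondeterministic machine can guess the flips one by one,
storing only the current proof and testing it on all random strings.
This takes polynomial space, so $L\in\PSPACE$ by Savitch's theorem \cite{Sav70}.
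\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Suppose that every proof in the sequence is rejected with probability at most $\eps$.
Call a vertex of $\cR$ \emph{reachable} if it is connected to $U^\st$.
We show by induction along the sequence that
\begin{equation}\label{eq:invariant}
\text{every live bank is $2\eps$-close to a reachable vertex.}
\end{equation}
This is true of $\pi^\st(x)$. Consider a later proof and a live bank $W_i$ in it.
It suffices to show that $W_i$ is $3\eps$-close to a reachable vertex.
Indeed, $3\eps\le\frac1{64}$, and by Test~2 each word of $W_i$ fails at most an $\eps$-fraction of the checks,
so \ref{C2} improves the distance to $2\eps$.

\emph{Case 1: the bank was live in the preceding proof.}
At most one of its entries has changed, and $1/N\le\eps$.
So it is $3\eps$-close to the same vertex as before.

\emph{Case 2: the bank has just become live.}
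Then only $b_i$ has changed. By Test~1 the other bank was live in the preceding proof.
It is therefore still live, and is $2\eps$-close to a reachable vertex $U_{1-i}$.
Define $U_i\in\cE^6$ by the equation $U_1=f_\mu(U_0)$.
Test~3 gives $\Delta(W_1,f_\mu(W_0))\le\eps$.
Since $f_\mu$ preserves distances, the triangle inequality gives $\Delta(W_i,U_i)\le3\eps$,
whether $i$ is $0$ or $1$.

It remains to show that $\mu$ is allowed at $U_0$, for then $U_i$ is reachable.
Only a swap needs an argument.
At position $j$, each equation of \eqref{eq:guard} involves at most three entries of the bank,
each at $j$ or at $\sigma(j)$.
By Test~3, $W_0$ violates the equation at no more than an $\eps$-fraction of the positions,
and we know that $\Delta(W_0,U_0)\le3\eps$.
So $U_0$ violates it at a fraction of the positions that is at most $\eps+3\cdot3\eps<\frac1{64}$.
At $U_0$ both sides of the equation are codewords, so they are equal by \ref{C2}.
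This proves \eqref{eq:invariant}.

The last proof has $U^\gl$ as a live bank.
By \eqref{eq:invariant} it is $2\eps$-close to a reachable vertex, and by \ref{C2} it equals that vertex.
Lemma~\ref{lem:reach} now gives $x\in L$, a contradiction.
\end{proof}

\section{$\PSPACE$-hardness of Approximation}

Apply the construction to one fixed $\PSPACE$-complete language,
and write down one constraint for each random string of $V$.
This gives the Reconfiguration Inapproximability Hypothesis, with no appeal to the PCP theorem.

\begin{corollary}
For some universal constant $q$, it is $\PSPACE$-hard to distinguish Boolean instances of
\textsc{Maxmin $q$-CSP Reconfiguration} of value $1$ from those of value less than $\frac12$.
\end{corollary}

As in \cite{HO24}, the reductions of \cite{Ohs23} carry the gap over to the reconfiguration versions of
\textsc{3-SAT}, \textsc{Independent Set}, \textsc{Vertex Cover}, and \textsc{Clique}.

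\end{document}
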